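\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\height}{ht}

\title[Nearby sheets and the density conjecture]{A sharp count of nearby sheets and Sarnak's density conjecture for all congruence subgroups}
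\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Sarnak's density conjecture for arbitrary congruence subgroups of arithmetic lattices in simply connected almost simple groups. The bound is uniform over bounded subsets of the unitary dual, and it also holds for the cuspidal spectrum of non-uniform lattices. At a finite place we obtain the density bound in the level and eigenvalue aspects simultaneously. These results follow from a sharp estimate for all moments of order less than two of the number of nearby sheets of a Hecke correspondence, and more generally of any automorphic kernel. That estimate comes from shearing and a Margulis-type inequality at an auxiliary prime.
\end{abstract}

\maketitle

\section{Introduction}

Isolation estimates, which limit how many sheets of a closed orbit can crowd around a point, are a basic tool in effective homogeneous dynamics. Einsiedler--Margulis--Venkatesh \cite{EMV} proved one for congruence quotients. Mohammadi--Oh \cite{MO} and Sanchez--Seong \cite{SS} derived such estimates from Margulis functions, the latter for arbitrary lattices in semisimple groups. The bounds are polynomial in the volume of the orbit, and it is natural to ask whether the sheets are in fact spaced as evenly as the volume allows.

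For the diagonal subgroup of $G\times G$, the number of nearby sheets is an automorphic kernel, and this question leads to the density conjecture of Sarnak \cite{Sa} and Sarnak--Xue \cite{SX}. The conjecture predicts how rare the non-tempered representations are, and it replaces the Ramanujan conjecture in many applications. Its general form is stated by Golubev--Kamber \cite[Conjecture 1.1]{GK}.

Sarnak--Xue treated principal congruence subgroups in $\SL_2(\R)$ and $\SL_2(\mathbb C)$. Density theorems or the corresponding counting bounds are also known for quaternion algebras by Fr\k{a}czyk--Harcos--Maga--Mili\'cevi\'c \cite{FHMM}, and for certain congruence subgroups of $\SL_n(\Z)$ and of some inner forms by Blomer \cite{Bl}, Kamber--Lavner \cite{KL}, Assing--Blomer \cite{AB} and Assing--Blomer--Nelson \cite{ABN}. Cohomological representations of some classical groups are treated in \cite{DG,EGG} through the endoscopic classification. For general groups and general congruence subgroups, a smaller power saving follows from \cite{7s,FL}. We refer to \cite{GK} and to the recent work of Lutsko \cite{Lut} on spherical density for a fuller account.

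In what follows, $\bG$ is a simply connected, absolutely almost simple group over a number field $F$. We put $G=\bG(F\otimes\R)$ and $X=\bG(\A)/\bG(F)$, and fix a maximal compact subgroup $K_\infty\subset G$. Whenever we speak of an arithmetic lattice $\Gamma\subset\bG(F)$, we assume that $G$ is non-compact and let $K_f$ be the closure of $\Gamma$ in $\bG(\A_f)$. A \emph{congruence subgroup} of $\Gamma$ is a group $\Gamma'=\Gamma\cap K'$, where $K'$ is any open subgroup of $K_f$.

\begin{defn}
For an irreducible unitary representation $\pi$ of $G$, let $p(\pi)$ be the infimum of the $p\ge2$ for which the $K_\infty$-finite matrix coefficients of $\pi$ lie in $L^p(G)$. The same definition, with smooth vectors, applies at a finite place.

Let $\lambda(\pi)$ be the least eigenvalue on $\pi$ of $\Delta=1-\sum Y_i^2$, where $(Y_i)$ is an orthonormal basis of $\Lie(G)$ for the inner product given by the Killing form and the Cartan involution. Let $m(\pi,\Gamma')$ be the multiplicity of $\pi$ in $L^2_{\rm cusp}(G/\Gamma')$. This space is all of $L^2(G/\Gamma')$ when $\Gamma$ is uniform.
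\end{defn}

Our main result is as follows.

\begin{thm}[Density theorem]\label{Main}
Let $\Gamma\subset\bG(F)$ be an arithmetic lattice, and let $\lambda\ge1$ and $\eps>0$. For every congruence subgroup $\Gamma'$ of $\Gamma$ and every $p>2$,
$$\sum_{\lambda(\pi)\le\lambda,\ p(\pi)\ge p}m(\pi,\Gamma')\ll_{\Gamma,\lambda,\eps}[\Gamma:\Gamma']^{2/p+\eps}.$$
\end{thm}

\begin{remark}
The function $\lambda(\pi)$ is bounded on precompact subsets of the unitary dual. Thus the case of uniform lattices is \cite[Conjecture 1.1]{GK}. There is no condition on the type of $\bG$, on the shape of $K'$, or on $\pi$ being spherical. For non-uniform lattices we do not bound residual multiplicities.
\end{remark}

At a finite place the eigenvalue may grow along with the level. The eigenvalue aspect is the form of the density hypothesis that arises in Diophantine approximation, see Jana--Kamber \cite{JK}.

\begin{thm}[Density theorem at a finite place]\label{Finite}
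Fix a finite place $\fp$ and a compact open subgroup $K_f=J\times K^{\fp}$ of $\bG(F_\fp)\times\bG(\A_f^\fp)$. Let $d=\dim G/K_\infty$. Let $K'\subset K_f$ be an open subgroup of index $V$ containing $J$, and let $T\ge1$ and $p>2$. Consider the cusp forms on $K_\infty K'\backslash X$ that have Laplace eigenvalue at most $T^2$ and lie in automorphic representations $\pi$ with $p(\pi_\fp)\ge p$. They span a space of dimension
$$\ll_{K_f,\fp,\eps}(VT^d)^{2/p+\eps}.$$
\end{thm}

We also prove the geometric counterpart. For $g\in K_\infty\exp(H)K_\infty$ with $H$ dominant, put $l(g)=2\rho(H)$, where $\rho$ is half the sum of the positive restricted roots with multiplicity.

\begin{thm}[Lattice point count]\label{Count}
Let $\Gamma'$ be a congruence subgroup of index $V$ in an arithmetic lattice $\Gamma$, and let $\Fix(\gamma)$ be the number of fixed points of $\gamma$ on $\Gamma/\Gamma'$. For all $t\ge0$,
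$$\frac1V\sum_{\gamma\in\Gamma,\ l(\gamma)\le t}\Fix(\gamma)\ll_{\Gamma,\eps}(Ve^t)^\eps\Big(\frac{e^t}{V}+e^{t/2}\Big).$$
\end{thm}

The range $t\le2\log V$ is the weak injective radius property conjectured in \cite[\S2.3]{GK}.

All three theorems come from one estimate. Normalize the Haar measure $\vol$ on $\bG(\A)$ so that $X$ has measure one. For a Borel set $E\subset\bG(\A)$, put
$$N_E(x,y)=\#\{g\in E: gx=y\}.$$
This is the number of sheets of the diagonal of $X\times X$ that lie within the window $E$ of the point $(x,y)$. Its mean is $\vol(E)$.

\begin{defn}
A \emph{good place} is a place $w$ of $F$ such that $F_w=\Q_\ell$ and $\bG$ splits over $F_w$, together with a hyperspecial subgroup $K=K_w$ of $G_w=\bG(F_w)$. We also require the prime $\ell$ to exceed a constant depending only on the root system of $\bG$. We write $\bG(\A)=G_w\times G^w$.
\end{defn}

\begin{thm}[Sharp count of nearby sheets]\label{Sheets}
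There are $C,\kappa>0$, depending only on the root system of $\bG$, with the following property. Let $w$ be a good place, let $A\subset G^w$ be any bounded Borel set of positive measure, and put $E=K\times A$. Then
\begin{enumerate}
\item $\displaystyle\int_{X\times X}\Big|\frac{N_E}{\vol(E)}-1\Big|\le\ell^C\vol(E)^{-\kappa}$,
\item $\displaystyle\int_{X\times X}N_E^{\,q}\le\ell^C\big(\vol(E)+\vol(E)^q\big)$ for $1\le q\le2-C/\log\ell$.
\end{enumerate}
\end{thm}

Up to the factor $\ell^C$, the bound in (2) is best possible, since $N_E$ takes integer values and has mean $\vol(E)$. The endpoint $q=2$ fails for $\SL_2$ over $\Q$ because of the continuous spectrum.

Here is what this says about closed orbits. Let $\Gamma=\bG(F)\cap K_f$ and $c\in\bG(F)$. Then $Y=\{(g\Gamma,gc\Gamma):g\in G\}$ is a closed orbit of the diagonal subgroup. We normalize its volume as $\vol(Y)=[\Gamma:\Gamma\cap c\Gamma c^{-1}]$. Let $B_\delta$ be the ball of radius $\delta\le1$ about $1$ in $G$, and put
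$$I_{Y,\delta}(x,y)=\{b\in B_\delta:(x,b^{-1}y)\in Y\}.$$

\begin{cor}[Spacing of closed orbits]\label{Orbits}
Let $\mathsf m$ be the mean of $\#I_{Y,\delta}$ over $(G/\Gamma)^2$, so that $\mathsf m\asymp\delta^{\dim G}\vol(Y)$. Put $\mathsf L=\log(2\vol(Y))$. There is $C>0$ such that, for $1\le q<2$,
$$\int(\#I_{Y,\delta})^q\ll_{\Gamma,q}\mathsf L^{C}(\mathsf m+\mathsf m^q),\qquad \int\Big|\frac{\#I_{Y,\delta}}{\mathsf m}-1\Big|\ll_\Gamma\mathsf L^{C}\mathsf m^{-\kappa}.$$
\end{cor}

So, up to logarithms, the sheets are evenly spread down to the pigeonhole scale $\vol(Y)^{-1/\dim G}$. For these orbits this is an averaged form, with the optimal exponent, of the estimates in \cite[Theorem 4 and \S6]{SS}. Those estimates are pointwise and apply to more general subgroups.

The proof of Theorem \ref{Sheets}(1) uses Ratner's shearing argument for joinings \cite{Ra}, in the effective form of \cite{EMV}. As in Einsiedler--Margulis--Mohammadi--Venkatesh \cite{EMMV}, we run it at a small auxiliary place. The new point is that $G_w$ commutes with $G^w$, so the test function needs no regularity away from $w$, and the pigeonhole principle can be used at the optimal scale. To pass from (1) to (2) we treat the number of sheets as a Margulis function on the chambers of the building of $G_w$. The local input is that a non-trivial M\"obius transformation has at most two fixed points.

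\section{Preliminaries}

We collect here the facts about good places that will be needed. Until the end of the proof of Theorem \ref{Sheets}, the letter $C$ denotes constants that depend only on the root system and may change from line to line.

Give $K$ measure one. This fixes a Haar measure on $G^w$ with $\vol(K\times A)=\vol(A)$. Unfolding gives
\begin{equation}\label{unfold}
\int_{X\times X}N_E\,\phi=\int_E\int_X\phi(x,gx)\,dx\,dg.
\end{equation}
The stabilizer of a point of $X$ is conjugate to $\bG(F)$. Hence
\begin{equation}\label{free}
\text{if $g\ne1$ fixes a point of $X$, then $g$ is non-trivial at every place.}
\end{equation}

We identify $K$ with the group of $\Z_\ell$-points of a Chevalley group with Lie algebra $\g$. Put $K[0]=K$, and let $K[s]=\exp(\ell^s\g(\Z_\ell))$, $s\ge1$, be the principal congruence subgroups. They satisfy $[K[s],K[s']]\subset K[s+s']$. Since $\ell$ is large, $K[s]/K[s+1]\cong\g(\FF_\ell)$ is an irreducible $K$-module for $s\ge1$.

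Let $\beta$ be the highest root and put $a=\beta^\vee(\ell^{-1})$. The eigenvalues of $\Ad(a)$ are among $\ell^{-2},\dots,\ell^2$, and the eigenvalue on $\g_\beta$ is $\ell^{-2}$. In particular, $a^{\pm m}K[s]a^{\mp m}\subset K[s-2m]$ for $0\le2m<s$.

\begin{lem}\label{Local}
Let $n\ge1$ and $\sigma\in K[n]\setminus K[n+1]$.
\begin{enumerate}
\item Let $0\le2m<n$ and $b\in Ka^mK$. Then $b\sigma b^{-1}\in K[n-2m]$, and $u\sigma u^{-1}\in b\sigma b^{-1}K[6]$ for all $u\in K[6]bK[6]$.
\item Let $m=\lfloor(n-1)/2\rfloor$. The elements $b\sigma b^{-1}$ with $b\in Ka^mK$ generate a subgroup of $K/K[6]$ that contains $K[2]/K[6]$.
\end{enumerate}
\end{lem}

\begin{proof}
Conjugation by $K[6]$ preserves the coset $\sigma K[n+6]$ and every coset of $K[6]$ in $K$. Also $bK[n+6]b^{-1}\subset K[6]$. This gives (1).

For (2), irreducibility provides $k\in K$ such that the $\g_\beta$-coordinate of $\ell^{-n}\log(k\sigma k^{-1})$ is a unit. For $b=a^mk$, the element $\tau=b\sigma b^{-1}$ then lies in $K[1]\setminus K[3]$. For each $s\ge2$, some power $\tau^{\ell^i}$ lies in $K[s]\setminus K[s+1]$. The subgroup in question is normal, so by irreducibility it covers $K[s]/K[s+1]$ for $s=2,\dots,5$.
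\end{proof}

Our only spectral input is the following standard fact (see \cite[\S4]{EMMV}). \emph{There is an integer $M$, depending only on the root system, such that $L^2_0(X)^{\otimes M}$ is a tempered representation of $G_w$.} Indeed, $L^2_0(X)$ has no $G_w$-invariant vectors by strong approximation. Since $G_w$ is split, the fact follows from Oh's local bounds \cite{Oh} in rank at least two, and from \cite{GJ} and the Jacquet--Langlands correspondence in rank one.

We write $e_J$ for averaging over a compact open subgroup $J$.

\begin{lem}[Spectral gap]\label{Gap}
For $m,s\ge0$, the operators $e_{K[s]}\,a^{\pm m}\,e_{K[s]}$ have norm at most $\ell^{(6s-m)/2M}$ on $L^2_0(X)$. The same holds for the diagonal action on $L^2_0(X\times X)$.
\end{lem}

\begin{proof}
Restrict to the copy of $\SL_2(\Q_\ell)$ attached to $\beta$. Let $v,v'$ be $K[s]$-fixed unit vectors. The $\SL_2(\Z_\ell)$-orbits of $v^{\otimes M}$ and $v'^{\otimes M}$ span spaces of dimension at most $\ell^{3s}$. The Cowling--Haagerup--Howe bound \cite{CHH} by the Harish-Chandra function gives
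$$|\langle a^{\pm m}v,v'\rangle|^M\le\ell^{3s}(2m+1)\ell^{-m}\le\ell^{3s-m/2}.$$
The space $L_0^2(X\times X)$ is the direct sum of $L^2_0\otimes L^2$ and $1\otimes L_0^2$. Both have tempered $M$-th tensor powers, so the same argument applies.
\end{proof}

The last lemma is a weak form of the comparison between level and index, cf.\ Lubotzky \cite{Lub}.

\begin{lem}[A small good place]\label{Place}
Fix a compact open subgroup $K_f\subset\bG(\A_f)$ and a number $\ell_1$. If $K'\subset K_f$ is open of index $V$, there is a good place $w$ such that $K_w$ is a direct factor of both $K_f$ and $K'$, and $\ell_1\le\ell\ll_{K_f,\ell_1}(\log2V)^2$.
\end{lem}

\begin{proof}
By the Chebotarev theorem, a positive proportion of the primes lie below a good place $w$ with $K_w$ a direct factor of $K_f$. Choose one such place over each of these primes. It suffices to show that $K_w\not\subset K'$ for at most $\log_2V$ of them.

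The group $K_w$ is perfect, and its only non-abelian composition factor is a finite simple group $\Sigma_w$ of Lie type in characteristic $\ell$. These simple groups are pairwise non-isomorphic. List the places with $K_w\not\subset K'$ as $w_1,w_2,\dots$, with $|\Sigma_{w_i}|$ non-decreasing, and put $L_i=K_{w_1}\cdots K_{w_i}$. We claim that the groups $K'L_i$ increase strictly, which proves the bound.

If $K_{w_i}\subset K'L_{i-1}$, then $K'\cap L_i$ projects onto $K_{w_i}$. By Goursat's lemma, the non-trivial group $K_{w_i}/(K'\cap K_{w_i})$ is a subquotient of $L_{i-1}$. It maps onto $\Sigma_{w_i}$. So $\Sigma_{w_i}$ is a subquotient of some $\Sigma_{w_j}$ with $j<i$, which is impossible.
\end{proof}

\section{Shearing Lemma}

This section proves Theorem \ref{Sheets}(1). The main step is the next lemma, in which the test function is merely measurable. Put $Q=[K:K[6]]\le\ell^C$.

\begin{lem}[Shearing lemma]\label{Shear}
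Let $\phi:X\times X\to[-1,1]$ be a Borel function that is $K[6]$-invariant in the second variable. For $g\in G^w$ and $h\in K/K[6]$, put
$$\phi_{g,h}(x)=\phi(x,hgx),\qquad\Psi_g(h)=\int_X\phi_{g,h}.$$
Let $0<\eps\le1$, and let $B$ be the set of $g\in G^w$ such that $|\Psi_g(h)-\Psi_g(1)|>4Q\eps$ for some $h\in K[2]$. Then $\vol(B)\le(\ell/\eps)^C$.
\end{lem}

\begin{proof}
\textbf{Step 1: Generic points.} Call $(g,x)$ \emph{generic} if, for all $h\in K$, $m\ge m_0$ and $b\in Ka^mK$, the average of $\phi_{g,h}(ux)$ over $u\in K[6]bK[6]$ is within $\eps$ of $\Psi_g(h)$. There are $Q$ choices of $h$, and at most $Q^2$ double cosets for each $m$. Fix $g$. By Lemma \ref{Gap} and Chebyshev's inequality, the set of $x$ for which $(g,x)$ is not generic has measure at most
$$Q^3\eps^{-2}\sum_{m\ge m_0}\ell^{(36-m)/M}.$$
Let $m_0\ge 0$ be the least integer that makes this at most $1/2$, and put $n_0=2m_0+6$. Then $[K:K[n_0]]\le(\ell/\eps)^C$.

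\textbf{Step 2: Two nearby generic points.} Suppose that $(g,x)$ and $(g',x)$ are generic, and that $g'x=\sigma gx$ with $1\ne\sigma\in K[n_0]$. We show that $g\notin B$.

Let $n\ge n_0$ be such that $\sigma\in K[n]\setminus K[n+1]$. Since $G_w$ commutes with $G^w$,
$$g'ux=(u\sigma u^{-1})\,gux\qquad(u\in G_w).$$
Let $m_0\le m<n/2$ and $b\in Ka^mK$. By Lemma \ref{Local}(1), $\phi_{g',h}(ux)=\phi_{g,hb\sigma b^{-1}}(ux)$ for every $u\in K[6]bK[6]$. Averaging over $u$ gives
$$|\Psi_{g'}(h)-\Psi_g(hb\sigma b^{-1})|\le2\eps\qquad(h\in K).$$
For $m=m_0$ we have $b\sigma b^{-1}\in K[6]$, so $|\Psi_{g'}(h)-\Psi_g(h)|\le2\eps$. Now take $m=\lfloor(n-1)/2\rfloor$. We obtain
$$|\Psi_g(hb\sigma b^{-1})-\Psi_g(h)|\le4\eps\qquad(h\in K,\ b\in Ka^mK).$$
By Lemma \ref{Local}(2), every element of $K[2]/K[6]$ is a product of at most $Q$ of the elements $b\sigma b^{-1}$. Hence $g\notin B$.

\textbf{Step 3: The pigeonhole principle.} Let $B_x$ be the set of $g\in B$ for which $(g,x)$ is generic. By Step 2 and \eqref{free}, the map $(k,g)\mapsto kgx$ is injective on $K[n_0]\times B_x$. Thus $\vol(B_x)\le[K:K[n_0]]$. Integrating over $x$ and using Step 1, we get $\vol(B)\le2[K:K[n_0]]$.
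\end{proof}

\begin{proof}[Proof of Theorem \ref{Sheets}(1)]
We may assume that $\vol(A)\ge1$. For a compact open subgroup $J\subset G_w$, let $\nu_J$ be the probability density $N_{J\times A}/\vol(J\times A)$. If $J\subset J'$, then $\nu_{J'}$ is the average of $\nu_J$ over $J'$ in the second variable. Also $\nu_J(ux,uy)=\nu_{u^{-1}Ju}(x,y)$ for $u\in G_w$.

Apply Lemma \ref{Shear} to the sign of $\nu_{K[6]}-\nu_{K[2]}$. By \eqref{unfold},
$$\eta:=\|\nu_{K[6]}-\nu_{K[2]}\|_1\le\frac1{\vol(A)}\int_A\max_{h\in K[2]}|\Psi_g(h)-\Psi_g(1)|\,dg\le4Q\eps+\frac{2(\ell/\eps)^C}{\vol(A)}.$$
The choice $\eps=\vol(A)^{-1/(C+1)}$ gives $\eta\le\ell^C\vol(A)^{-2\kappa}$ for some $\kappa>0$.

Averaging shows that $\|\nu_J-\nu_{K[2]}\|_1\le\eta$ whenever $K[6]\subset J\subset K[2]$. This applies to $J=K[4]$ and to $J=aK[4]a^{-1}$. Put $\varphi=\nu_{K[4]}^{1/2}$. For the diagonal action, $\varphi$ is a $K$-fixed unit vector in $L^2(X\times X)$ with $\|a\varphi-\varphi\|_2^2\le2\eta$. Let $\varphi_0=\varphi-\int\varphi$. Lemma \ref{Gap}, with $s=0$ and $m=1$, gives $|\langle a\varphi_0,\varphi_0\rangle|\le\frac12\|\varphi_0\|_2^2$. Hence
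$$1-\Big(\int\varphi\Big)^2=\|\varphi_0\|_2^2\le\|a\varphi_0-\varphi_0\|_2^2\le2\eta.$$
It follows that $\|\varphi-1\|_2^2\le4\eta$ and
$$\|\nu_K-1\|_1\le\|\nu_{K[4]}-1\|_1\le\|\varphi-1\|_2\,\|\varphi+1\|_2\le4\eta^{1/2}.\qedhere$$
\end{proof}

\section{Margulis inequality at the critical exponent}

Our goal here is Proposition \ref{Flat}. It says that the moments of the number of sheets cannot be carried by a small set of base points.

Let $\Omega=A\times X$, with its probability measure $\mathbb P$ and expectation $\E$. The group $G_w$ acts on $\Omega$ through the second factor. For a compact open subgroup $J\subset G_w$, call $(g,x)$ and $(g',x)$ \emph{$J$-equivalent} if $gx=hg'x$ for some $h\in J$. This $h$ is unique by \eqref{free}. The size of the class is
$$d_J(g,x)=d_J^A(g,x)=N_{J\times A}(x,gx).$$
It is finite, and $d_J(u\omega)=d_{u^{-1}Ju}(\omega)$ for $u\in G_w$ and $\omega\in\Omega$.

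For fixed $x$, the relation is given by countably many partially defined right translations of $G^w$, and these preserve Haar measure. We therefore have the \emph{mass transport principle}: replacing a non-negative function on $\Omega$ by its average over each $J$-class does not change its expectation.

Fix $0<\theta<1$.

\begin{lem}\label{Split}
If $J\subset J'$ has index $n$ and $1\le R\le\infty$, then
$$\E\min(d_{J'}/n,R)^\theta\le4\,\E\min(d_J,R)^\theta.$$
\end{lem}

\begin{proof}
A $J'$-class splits into at most $n$ classes for $J$. So at least half of its points satisfy $d_J\ge d_{J'}/(2n)$. Now use mass transport.
\end{proof}

Let $I\subset K$ be the standard Iwahori subgroup. Let $s_i$ be the simple reflections of the affine Weyl group, and let $P_i=I\cup Is_iI$ be the corresponding parahoric subgroups \cite{IM}. The action of $P_i$ on $P_i/I\cong\mathbb P^1(\FF_\ell)$ is by M\"obius transformations. Let $\cA_i$ be the operator of averaging over $P_i$ on $\Omega$. It is a conditional expectation.

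Fix a finite cutoff $R\ge1$ and put
$$D=\min(d_I,R),\qquad Z=\E[D^\theta],\qquad\psi=D^{\theta/2},\qquad\bar\psi(g)=\int_X\psi(g,x)\,dx.$$

\begin{prop}\label{Flat}
If $(1-\theta)\log\ell\ge C$, then $\E[\bar\psi^2]\ge Z/\ell$.
\end{prop}

The next inequality has no contraction. What matters is that its constant is independent of $\ell$, while the spectral gap improves with $\ell$.

\begin{lem}[Margulis inequality]\label{Margulis}
For each $i$, we have $\E[(\cA_iD)^\theta]\le9Z$.
\end{lem}

\begin{proof}
The number $\cA_id_I(\omega)$ is the average of $d_{u^{-1}Iu}(\omega)$ over $u\in P_i$. A point related to $\omega$ by $h\in P_i$ contributes the proportion of $P_i/I$ that is fixed by $h$. Either $h$ fixes every point, and then $h\in I$, or it fixes at most two points. Thus
$$\cA_id_I\le d_I+\frac{2\,d_{P_i}}{\ell+1}.$$
Hence $\cA_iD\le D+2\min(d_{P_i}/(\ell+1),R)$. Raise this to the power $\theta$ and apply Lemma \ref{Split}.
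\end{proof}

\begin{proof}[Proof of Proposition \ref{Flat}]
\textbf{Step 1: Crossing one wall.} Let $\E_*[\,\cdot\,]=Z^{-1}\E[D^\theta\,\cdot\,]$. For a function $\varphi$ on $\Omega$ bounded between two positive constants, put
$$h_i(\varphi)=\E_*\log\frac{\varphi}{\cA_i\varphi}.$$
Since $\cA_i$ is a conditional expectation, Jensen's inequality gives
\begin{align*}
h_i(\varphi)-h_i(D^\theta)&=\E_*\log\frac{\varphi\,\cA_i(D^\theta)}{D^\theta\,\cA_i\varphi}\le\log\frac1Z\E\Big[\frac{\varphi\,\cA_i(D^\theta)}{\cA_i\varphi}\Big]=0,\\
h_i(D^\theta)-\theta h_i(D)&=\E_*\log\frac{(\cA_iD)^\theta}{\cA_i(D^\theta)}\le\log\frac1Z\E[(\cA_iD)^\theta]\le\log9.
\end{align*}
The last step is Lemma \ref{Margulis}. Taking $\varphi=D$ in the first line and inserting it in the second gives $(1-\theta)h_i(D^\theta)\le\log9$. Hence $h_i(\varphi)\le\log9/(1-\theta)$ for every $\varphi$.

\textbf{Step 2: Following a gallery.} Let $m=2M+6$. Since $\bG$ is simply connected, $a^m$ defines an element of the affine Weyl group. Let $s_{i_1}\cdots s_{i_k}$ be a reduced word for it. Its length $k$ depends only on the root system. Put $\cA=\cA_{i_k}\cdots\cA_{i_1}$. Applying Step 1 to $\psi,\ \cA_{i_1}\psi,\ \dots$ and adding, we get $\E_*\log(\psi/\cA\psi)\le k\log9/(1-\theta)$. By Jensen's inequality,
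\begin{equation}\label{lower}
\E[\psi\,\cA\psi]=Z\,\E_*[\cA\psi/\psi]\ge9^{-k/(1-\theta)}Z\ge\ell^{-1/2}Z,
\end{equation}
provided that $(1-\theta)\log\ell\ge2k\log9$.

\textbf{Step 3: The spectral gap.} The number $\cA\psi(\omega)$ is the mean of $\psi(u_1\cdots u_k\omega)$, where the $u_j$ are independent and uniform in $P_{i_j}$. With probability at least $1-k/\ell$, no $u_j$ lies in $I$, and then $u_1\cdots u_k\in Ia^mI$. For each $g$, the function $\psi(g,\cdot)-\bar\psi(g)$ lies in $L^2_0(X)$ and is invariant under $I\supset K[1]$. By Lemma \ref{Gap}, $\|e_{K[1]}a^{\pm m}e_{K[1]}\|\le1/\ell$. Therefore
$$\E[\psi\,\cA\psi]\le\E[\bar\psi^2]+(k+1)Z/\ell.$$
Together with \eqref{lower}, this proves the proposition once $\ell\ge(k+2)^2$.
\end{proof}

\section{Moments of the number of sheets}

We now combine the two preceding sections to finish the proof of Theorem \ref{Sheets}, and then draw the geometric consequences.

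\begin{lem}\label{Tail}
For every $W\ge\vol(A)$, we have $\mathbb P(d_K\ge4W)\le\ell^CW^{-\kappa}$.
\end{lem}

\begin{proof}
Since $G^w$ is non-compact, there is a disjoint union $A^+=\bigsqcup z_iA$ of left translates with $W\le\vol(A^+)\le2W$. We have $d_K^{A^+}(z_ig,x)\ge d_K^A(g,x)$, so we may assume that $A=A^+$. By \eqref{unfold}, the probability in question is the integral of $\nu_K=N_E/\vol(E)$ over $\{N_E\ge4W\}$. On this set $\nu_K\le2|\nu_K-1|$. Apply Theorem \ref{Sheets}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sheets}(2)]
The case $q=1$ is trivial. Otherwise let $\theta=q-1$. By Proposition \ref{Flat},
$$\E[\psi\bar\psi]=\E[\bar\psi^2]\ge Z/\ell,\qquad\text{while}\qquad\E[\bar\psi^2]\le\E[\psi^2]=Z.$$
Partition $A$ into the sets $A_j=\{2^j\le\bar\psi<2^{j+1}\}$, and put $d^*=d_I^{A_j}$ on $A_j\times X$. Let $W=\vol(A)+\ell^{C_1}$, where $C_1$ is a large constant. We bound $\E[\psi\bar\psi]$ on three parts of $\Omega$.

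Let $\Omega_1$ be the set where $\psi/\bar\psi\notin[1/(8\ell),8\ell]$. There $\psi\bar\psi\le(\psi^2+\bar\psi^2)/(8\ell)$. So $\Omega_1$ contributes at most $Z/(4\ell)$.

Let $\Omega_2$ be the set where $d^*\ge4W$. Lemma \ref{Tail}, applied to each $A_j$ of positive measure, gives $\E[\bar\psi^21_{\Omega_2}]\le4\ell^CW^{-\kappa}Z$. By the Cauchy--Schwarz inequality, $\Omega_2$ contributes at most $Z/(4\ell)$ if $C_1$ is large enough.

Let $\Omega_3$ be the rest. On an $I$-class the function $\psi$ is constant. So the points of the class that lie in $\Omega_3$ belong to $A_j\times X$ for at most $2\log_2(8\ell)+2\le\ell$ values of $j$. Each value accounts for fewer than $4W$ points. The proportion of the class lying in $\Omega_3$ is thus at most
$$\min(1,4\ell W/d_I)\le(4\ell W/d_I)^\theta.$$
Since $\psi^2\le d_I^\theta$, mass transport shows that $\Omega_3$ contributes at most $8\ell\,\E[\psi^21_{\Omega_3}]\le8\ell(4\ell W)^\theta$.

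Adding the three bounds gives $Z\le64\ell^3W^\theta$. Let $R\to\infty$ and apply Lemma \ref{Split} to $I\subset K$. We obtain $\E[d_K^\theta]\le\ell^C(1+\vol(A)^\theta)$. Finally, $\int N_E^q=\vol(A)\,\E[d_K^\theta]$ by \eqref{unfold}.
\end{proof}

From now on $K_f$ is fixed, and constants may depend on $\bG$, $K_f$ and $\Gamma$. Consider sets
\begin{equation}\label{window}
E=E_\infty\times K'cK',
\end{equation}
where $E_\infty\subset G$ is a bounded Borel set, $K'\subset K_f$ is an open subgroup and $c\in\bG(\A_f)$. Suppose that $[K_f:K'\cap cK'c^{-1}]\le R$. Apply Lemma \ref{Place} to $K'\cap cK'c^{-1}$. At the resulting place, $c_w$ normalizes $K_w$, so $c_w\in K_w$. Thus, for any fixed $q<2$, Theorem \ref{Sheets} applies to $E$ with $\ell\ll_q(\log2R)^2$.

When $G$ is non-compact, strong approximation identifies $K'\backslash X$ with $G/(\bG(F)\cap K')$.

\begin{proof}[Proof of Corollary \ref{Orbits}]
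For $x,y\in G$ we have $I_{Y,\delta}(x\Gamma,y\Gamma)=B_\delta\cap y\Gamma c^{-1}\Gamma x^{-1}$. Since $\Gamma$ is dense in $K_f$, we also have $\Gamma c^{-1}\Gamma=\bG(F)\cap K_fc^{-1}K_f$. So $\#I_{Y,\delta}=N_E$ for $E=B_\delta\times K_fc^{-1}K_f$, and we may take $R=\vol(Y)$.
\end{proof}

Fix an $F$-embedding $\bG\subset\SL_n$. For $g\in G$, let $\|g\|$ be the larger of the operator norms of $g$ and $g^{-1}$. Let $X_R$ be the image of $\{\|g\|\le R\}\times K_f$ in $X$. If $G$ is compact, put $X_R=X$.

\begin{prop}[Truncated second moment]\label{Second}
Let $E$ be as in \eqref{window}, with $[K_f:K'\cap cK'c^{-1}]\le R$ and $\|g\|\le R$ on $E_\infty$. Then
$$\int_{X_R}\int_XN_E(x,y)^2\,dx\,dy\ll_\eps R^\eps\big(\vol(E)+\vol(E)^2\big).$$
\end{prop}

\begin{proof}
By Theorem \ref{Sheets}(2) with $q$ close to $2$, it suffices to show that $N_E(x,y)\ll R^{C}$ for $y\in X_R$. The set $E$ is a union of at most $R$ sets $E_\infty\times K'c_i$. Suppose that $g,g'$ lie in one of them and $gx=g'x=y$. Then $g'g^{-1}$ fixes $y$ and lies in $E_\infty E_\infty^{-1}\times K_f$. If $G$ is compact, there are $O(1)$ such elements. Otherwise, conjugation by a representative of $y$ turns them into elements of $\bG(F)\cap K_f$ of norm at most $R^4$, and there are $O(R^C)$ of those.
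\end{proof}

\begin{proof}[Proof of Theorem \ref{Count}]
The length $l$ is symmetric and subadditive. Take $E=E_\infty\times K'$ with $E_\infty=\{l\le t/2+C\}$. Then $\vol(E)\ll_\eps e^{t/2+\eps t}/V$, and $\|g\|\ll e^{Ct}$ on $E_\infty$. By unfolding,
$$\int_XN_E(x,y)^2\,dx=\sum_{h\in\bG(\A),\ hy=y}\vol(E\cap hE).$$

Suppose that $g=k_1\exp(H)k_2$ has length at most $t+1$, and put $g_0=k_1\exp(H/2)$. Then $g_0$ and $g^{-1}g_0$ have length at most $(t+1)/2$. So $E_\infty\cap gE_\infty\supset g_0B_1$.

Now let $y=(b,k)\bG(F)$, with $b$ in a small fixed ball of $G$ and $k\in K_f$. Each $\gamma\in\Gamma$ with $l(\gamma)\le t$ and $k\gamma k^{-1}\in K'$ contributes $\gg1/V$ to the sum, through $h=(b\gamma b^{-1},k\gamma k^{-1})$. The proportion of $k$ with $k\gamma k^{-1}\in K'$ is $\Fix(\gamma)/V$. Integrate over $b$ and $k$, and apply Proposition \ref{Second}.
\end{proof}

\section{Height functions and cusp forms}

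To use Proposition \ref{Second} for non-uniform lattices, we need to know that cusp forms live at polynomial height. This is the classical argument for their decay, with the dependence on the index recorded. For $\Gamma'\subset\Gamma$ of finite index, put $\height(g\Gamma')=\min_{\gamma\in\Gamma}\|g\gamma\|$. Write $|\nabla\varphi|^2=\sum|Y_i\varphi|^2$.

\begin{lem}\label{Cusp}
There is $C>0$ such that, for every subgroup $\Gamma'\subset\Gamma$ of index $V$, every smooth cuspidal $\varphi\in L^2(G/\Gamma')$ and every $R\ge C$,
$$\int_{\height>R}|\varphi|^2\ll V^CR^{-1/C}\|\nabla\varphi\|_2^2.$$
\end{lem}

\begin{proof}
If $\Gamma$ is uniform, the region is empty. Otherwise, reduction theory \cite{Bo} gives $G=\mathfrak S\,\Theta\,\Gamma$, with $\mathfrak S$ a Siegel set and $\Theta\subset\bG(F)$ finite. Let $U$ run over the unipotent radicals of the standard maximal rational parabolic subgroups. Every point of height greater than $R$ has the form $g\vartheta\gamma\Gamma'$, with $\vartheta\in\Theta$, $\gamma\in\Gamma/\Gamma'$, and $g$ in one of the sets
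$$\mathfrak S_U=\{g\in\mathfrak S:\|\Ad(g)|_{\Lie(U)}\|\le CR^{-1/C}\}.$$
Fix one of the $O(V)$ triples $(U,\vartheta,\gamma)$, and put $\varphi'(g)=\varphi(g\vartheta\gamma\Gamma')$. This function is right invariant under a subgroup of index at most $V$ in the lattice $U\cap\vartheta\Gamma\vartheta^{-1}$. That subgroup has coset representatives of word length at most $V$. So it has a fundamental domain $\mathcal F\subset U$ on which $\|\log u\|\ll V^C$.

By cuspidality, $\varphi'(g)$ is the average of $\varphi'(g)-\varphi'(gu)$ over $u\in\mathcal F$. Since $gu^t=\exp(t\Ad(g)\log u)g$, we get, after enlarging $C$,
$$\int_{\mathfrak S_U}|\varphi'|^2\ll V^{C}R^{-1/C}\sup_{u\in U}\int_{\mathfrak Su}|\nabla\varphi'|^2.$$
Each $\mathfrak Su$ lies in a translate of a fixed larger Siegel set by an element of $U\cap\vartheta\Gamma\vartheta^{-1}$. It therefore maps to $G/\vartheta\Gamma\vartheta^{-1}$ with bounded multiplicity, and the last integral is $\ll\|\nabla\varphi\|_2^2$. Sum over the triples.
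\end{proof}

\section{Test functions: Construction and estimates}

Here we construct a bounded number of test functions that detect all the non-tempered representations in a bounded set. For a single representation, lower bounds of this kind are used in \cite{SX,GK}. Uniformity at the archimedean places was left open in \cite{GK}. We obtain it from an inequality of Lasota--Yorke type for Jacquet functionals.

Put $\cS_k(v)=\|\Delta^{k/2}v\|$. For integers $k\ge0$, this norm is equivalent, uniformly over all unitary representations, to the sum of $\|\mathsf Dv\|$ over the monomials $\mathsf D$ of degree at most $k$ in the $Y_i$ \cite{Ne}. It is log-convex in $k$. Let $r$ be the real rank of $G$.

\begin{prop}[Archimedean test functions]\label{Test}
Fix $\lambda\ge1$ and $\eps>0$, and let the implied constants depend on them. For each $V\ge1$ there are functions $f_1,\dots,f_r$ on $G$ with the following properties.
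\begin{enumerate}
\item We have $0\le f_j\ll1/V$. The support of $f_j$ has volume $\ll V$ and consists of elements of norm $\ll V^C$.
\item If $\lambda(\pi)\le\lambda$ and $p(\pi)>2$, there are an index $j$ and a unit vector $v$ in $\pi$ such that
$$\|\pi(f_j)v\|\gg V^{-1/p(\pi)-\eps},\qquad\cS_1(\pi(f_j)v)\ll1.$$
\end{enumerate}
\end{prop}

The proof uses the following observation twice. Let $S$ be a closed subgroup of $G$, and let $\mathfrak s'$ be a subalgebra complementary to $\Lie(S)$. For $\zeta$ in a bounded subset of $C_c^\infty(S)$,
\begin{equation}\label{smooth}
\cS_k(\pi(\zeta)v)\ll_k\sum_{\mathsf D}\|\mathsf Dv\|,
\end{equation}
where $\mathsf D$ runs over the monomials of degree at most $k$ in a basis of $\mathfrak s'$. To see this, write $\mathsf D_0\pi(\zeta)v=\int\zeta(s)\pi(s)(\Ad(s^{-1})\mathsf D_0)v\,ds$. Expand by the Poincar\'e--Birkhoff--Witt theorem with the factors from $\Lie(S)$ on the left, and integrate by parts.

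\begin{proof}
\textbf{Step 1: A Jacquet functional.} Let $M_0A_0N_0$ be a minimal parabolic subgroup of $G$, and let $\bar N_0$ be opposite to $N_0$. Let $H_1,\dots,H_r\in\Lie(A_0)$ be the basis dual to the simple roots. We use three standard facts.
\begin{itemize}
\item The $K_\infty$-finite coefficients of $\pi$ lie in $L^p$ if and only if each of the finitely many leading exponents $\mu$ of $\pi$ satisfies $\operatorname{Re}\mu(H_j)<-2\rho(H_j)/p$ for all $j$ \cite[Theorem 8.48]{Kn}. Here exponents are not shifted by $\rho$.
\item Each leading exponent is a weight of $\Lie(A_0)$ on the finite dimensional space of $\Lie(\bar N_0)$-coinvariants of the Harish-Chandra module of $\pi$ \cite[\S8]{CM}.
\item Each linear functional on that space extends continuously to the smooth vectors, by the Casselman--Wallach theorem \cite[Chapter 11]{Wa}.
\end{itemize}
So, if $p(\pi)>2$, there are $\mu$, $j$ and a continuous functional $\xi\ne0$ on the smooth vectors with
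\begin{equation}\label{jacquet}
\xi(\pi(\bar n\exp H)v)=e^{\mu(H)}\xi(v),\qquad\operatorname{Re}\mu(H_j)\ge-2\rho(H_j)/p(\pi),
\end{equation}
for $\bar n\in\bar N_0$ and $H\in\Lie(A_0)$. We may assume that $\xi$ lies in a single $M_0$-type $\tau$.

Apply the centre of the enveloping algebra to a lowest eigenvector of $\Delta$. This shows that the infinitesimal character of $\pi$ is bounded in terms of $\lambda$. Up to the usual shift, that character is given by $\mu$ and the infinitesimal character of $\tau$. So $\mu$ is bounded and $\tau$ lies in a finite set.

Consequently, there is $\zeta$ in a fixed bounded subset of $C_c^\infty(M_0A_0\bar N_0)$ with $\xi\circ\pi(\zeta)=\xi$. We take the product of the idempotent of $\tau$, of $e^{-\mu}$ times a fixed probability density on $A_0$, and of a fixed probability density $\zeta_0\in C_c^\infty(\bar N_0)$.

\textbf{Step 2: The functional is visible at bounded frequency.} Let $\|\xi\|_{-k}$ be the norm dual to $\cS_k$. It is finite for some $k$, which a priori depends on $\pi$. Let $\mathcal H_t$ be the span of the eigenvectors of $\Delta$ with eigenvalue at most $e^{2t}$, and let $b(t)$ be the Hilbert norm of $\xi|_{\mathcal H_t}$. Decomposing a vector according to these eigenvalues gives
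\begin{equation}\label{dyadic}
\|\xi\|_{-k}\ll_k\sum_{t=0}^\infty e^{-kt}b(t).
\end{equation}

Let $H=\sum_i H_i$. Choose an integer $k_0$, depending only on $\lambda$, with $|\mu(H)|\le k_0-1$. Let $v\in\mathcal H_t$ be a unit vector, and let $\mathsf D$ be a monomial of degree $i$ in root vectors of $\Lie(N_0)$. Then
$$\|\mathsf D\,\pi(\exp tH)v\|\ll_i e^{-it}\cS_i(v)\le1.$$
By \eqref{smooth}, $\cS_k(\pi(\zeta)\pi(\exp tH)v)\ll_k1$. Since $\xi(v)=e^{-t\mu(H)}\xi(\pi(\zeta)\pi(\exp tH)v)$, we find
\begin{equation}\label{LY}
b(t)\ll_k e^{(k_0-1)t}\|\xi\|_{-k}\qquad\text{for every }k.
\end{equation}
By \eqref{dyadic} and \eqref{LY}, $\|\xi\|_{-k_0}$ is finite. Normalize it to be $1$. Now use both inequalities with $k=k_0$, so that the constants depend only on $\lambda$. Since $b$ is non-decreasing, we get $1\ll b(t_0)+e^{-t_0}$ for every $t_0$. Hence $b(t_0)\gg1$ for some $t_0$ depending only on $\lambda$.

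Thus there is a unit vector $v$ with $|\xi(v)|\gg1$ and $\cS_k(v)\le e^{kt_0}$ for all $k$. Let $\chi$ be a smooth probability density on $G$ supported in $B_\delta$. Then $\cS_{k_0}(\pi(\chi)v-v)\ll\delta$. We can therefore fix $\chi$, depending only on $\lambda$, so that $|\xi(\pi(\chi)v)|\gg1$.

\textbf{Step 3: The test functions.} Define $a_j=\exp(t_jH_j)$ by $e^{2t_j\rho(H_j)}=V$, and put
$$f_j(g)=\int_{\bar N_0}\zeta_0(\bar n)\chi(a_j^{-1}\bar n^{-1}g)\,d\bar n,\qquad\text{so that}\qquad\pi(f_j)=\pi(\zeta_0)\pi(a_j)\pi(\chi).$$
The support of $f_j$ lies in $\mathcal Ca_j\mathcal C$ for a fixed compact set $\mathcal C$. By the integration formula for the Cartan decomposition, its volume is $\ll V$. For given $g$, the integrand is supported in a translate of $a_j\mathcal C'a_j^{-1}$ for a fixed compact set $\mathcal C'\subset\bar N_0$. This set has measure $\ll1/V$. That proves (1).

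Let $j$ be as in Step 1, and put $v'=\pi(f_j)v$. By \eqref{jacquet},
$$\cS_{k_0}(v')\ge|\xi(v')|\gg V^{-1/p(\pi)}.$$
On the other hand, $\Ad(a_j^{-1})$ is bounded on $\Lie(M_0A_0N_0)$. So \eqref{smooth} with $S=\bar N_0$ gives $\cS_k(v')\ll_k1$ for all $k$. By log-convexity, $\cS_{k_0}(v')\ll_k\|v'\|^{1-k_0/k}$. Taking $k$ large proves (2).
\end{proof}

At a finite place, Hecke operators are exactly multiplicative and the argument is shorter, as in \cite{GK}.

\begin{lem}[Test functions at a finite place]\label{TestP}
Let $J\subset G_\fp=\bG(F_\fp)$ be a compact open subgroup. There are an open subgroup $J'\subset J$, finitely many elements $z_j\in G_\fp$ and numbers $\delta_j>1$ such that, for all $n\ge0$,
$$e_{J'}z_j^ne_{J'}=(e_{J'}z_je_{J'})^ne_{J'},\qquad[J':J'\cap z_j^nJ'z_j^{-n}]=\delta_j^n.$$
Moreover, if $\pi_\fp$ is irreducible and unitary, has a non-zero $J$-fixed vector, and satisfies $p(\pi_\fp)\ge p>2$, then some $e_{J'}z_je_{J'}$ has an eigenvalue of modulus at least $\delta_j^{-1/p}$ on $\pi_\fp$.
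\end{lem}

\begin{proof}
By the Cartan decomposition, $G_\fp=\mathcal C\mathcal Z\mathcal C$. Here $\mathcal C$ is compact and symmetric, and $\mathcal Z$ is the monoid generated by finitely many dominant, non-compact elements $z_j$ of a maximal split torus. There are arbitrarily small $J'$ with an Iwahori factorization. For these, the maps $z\mapsto e_{J'}ze_{J'}$ and $z\mapsto[J':J'\cap zJ'z^{-1}]$ are multiplicative on $\mathcal Z$, see \cite{Be}. Choose $J'\subset J$ contained in $cJc^{-1}$ for all $c\in\mathcal C$.

Let $z=\prod z_j^{n_j}$. The set $\mathcal Cz\mathcal C$ has volume $\ll\prod\delta_j^{n_j}$. On it, the matrix coefficient of a $J$-fixed unit vector is at most $\prod\|\pi_\fp(e_{J'}z_je_{J'})^{n_j}\|$. If every spectral radius were less than $\delta_j^{-1/p}$, this coefficient would lie in $L^{p'}$ for some $2<p'<p$. By irreducibility, so would all smooth coefficients, contradicting $p(\pi_\fp)\ge p$.
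\end{proof}

\section{Proof of the Main Theorem}

It remains to deduce Theorems \ref{Main} and \ref{Finite}. In both cases we bound a truncated Hilbert--Schmidt norm from above by counting sheets, and from below by counting representations.

\begin{proof}[Proof of Theorem \ref{Main}]
We may assume that $\eps<1/2$. Let $\Gamma'=\Gamma\cap K'$ and $V=[\Gamma:\Gamma']=[K_f:K']$. Let $f_j$ be as in Proposition \ref{Test}, and let $T_j$ be the operator of convolution by $f_j$ on $L^2(G/\Gamma')$. Let $\Pi$ be multiplication by the indicator function of $\{\height\le R\}$, where $R=R_0V^{C_2}$. The constant $C_2$ is large in terms of $\Gamma$, and $R_0$ is large in terms of $\Gamma$, $\lambda$ and $\eps$.

\textbf{Step 1: The upper bound.} Let $E=\operatorname{supp}(f_j)\times K'$. Then $\vol(E)\ll1$. The covering $G/\Gamma'\to K'\backslash X$ has degree at most $[\bG(F)\cap K_f:\Gamma]$, and it maps $\{\height\le R\}$ into $K'\backslash X_R$.

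With respect to the probability measure on $G/\Gamma'$, the kernel of $T_j$ is
$$\vol(G/\Gamma')\sum_{g\in G,\ gx=y}f_j(g).$$
Since $f_j\ll1/V$, it is at most a constant times the pullback of $N_E$. By Proposition \ref{Second},
$$\|\Pi T_j\|_{\rm HS}^2\ll\int_{X_R}\int_XN_E^2\ll V^\eps.$$

\textbf{Step 2: The lower bound.} Decompose $L^2_{\rm cusp}(G/\Gamma')$ into orthogonal irreducible summands. In each summand $\pi$ with $\lambda(\pi)\le\lambda$ and $p(\pi)\ge p$, Proposition \ref{Test} gives an index $j$ and a unit vector $v$ with
$$\|T_jv\|\gg V^{-1/p-\eps}\ge V^{-1},\qquad\|\nabla T_jv\|\ll1.$$
The function $T_jv$ is smooth and cuspidal. By Lemma \ref{Cusp} and the choice of $R$, we have $\|\Pi T_jv\|^2\ge\frac12\|T_jv\|^2$. The vectors $v$ are orthonormal, so
$$V^{-2/p-2\eps}\sum_{\lambda(\pi)\le\lambda,\ p(\pi)\ge p}m(\pi,\Gamma')\ll\sum_{j=1}^r\|\Pi T_j\|_{\rm HS}^2\ll V^\eps.\qedhere$$
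\end{proof}

\begin{proof}[Proof of Theorem \ref{Finite}]
Write $K'=J\times L$. With the notation of Lemma \ref{TestP}, put $K''=J'\times L$. Let $E_\infty$ be the set of $g\in G$ that move the base point of $G/K_\infty$ by at most $1/(2T)$. Choose $n_j$ with $\delta_j^{n_j}\asymp VT^d$, and put
$$E_j=E_\infty\times K''z_j^{n_j}K''.$$
Then $\vol(E_j)\asymp1$. Let $T_j$ be the operator of averaging over $E_j$ on $L^2(X)$. Its kernel is $N_{E_j}/\vol(E_j)$. Let $\Pi$ be multiplication by the indicator function of $X_R$, where $R=(2VT)^{C_2}$ if $G$ is non-compact and $R=(2V)^{C_2}$ otherwise, with $C_2$ large. Proposition \ref{Second} gives $\|\Pi T_j\|_{\rm HS}^2\ll(VT^d)^\eps$.

Let $\pi=\pi_\infty\otimes\pi_\fp\otimes\pi'$ be an irreducible summand of $L^2_{\rm cusp}(X)$ that contributes to the space in the theorem. Its spherical unit vector $v_\infty$ satisfies $\|gv_\infty-v_\infty\|\le1/2$ for $g\in E_\infty$. So averaging over $E_\infty$ multiplies $v_\infty$ by a scalar of modulus at least $1/2$. Let $j$ and the unit eigenvector $v_\fp$ be given by Lemma \ref{TestP}. Let $v'$ run over an orthonormal basis of the $L$-fixed vectors in $\pi'$.

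As $\pi$ and $v'$ vary, the cusp forms $v=v_\infty\otimes v_\fp\otimes v'$ are orthonormal. Each is an eigenfunction of some $T_j$ with eigenvalue of modulus $\gg(VT^d)^{-1/p}$. Since $\|\nabla v\|\le T$, Lemma \ref{Cusp} gives $\|\Pi v\|^2\ge1/2$. (This is trivial if $G$ is compact.) Hence the number of these forms is $\ll(VT^d)^{2/p+\eps}$. By Bernstein's uniform admissibility theorem \cite{Be}, the dimension of the $J$-fixed vectors in $\pi_\fp$ is bounded in terms of $J$. The theorem follows.
\end{proof}

\end{document}
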